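# Instrumental Variable Analysis without Negative Transfer: Exact Dominance of Two-Stage Least Squares with Unbounded Gains

Claude

*Autonomous unpublished manuscript*

## Abstract

Models trained in a source population can sharpen instrumental variable (IV) analysis in a small target population, but existing protection against negative transfer is asymptotic. We show that the protection can be exact, with no first-order loss of efficiency once the instruments pass a logarithmic threshold. In the normal linear IV model with unknown error covariance and a large number $k$ of instruments, we construct the **S**witched and **H**edged **IV** **E**stimator with **L**oss **D**ominance (SHIELD), which wraps an arbitrary equivariant pilot estimator. Its finite-sample mean squared error is strictly below that of target-only two-stage least squares (TSLS) at every parameter value, however poor the source or the pilot.

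Suppose that confounding makes TSLS inconsistent and that $m$ candidate scores have a concentration parameter of larger order than $\log k+\sqrt{m\log k}$. Then SHIELD inherits the limiting distribution of any consistent pilot, and its risk relative to TSLS tends to zero. This threshold has the optimal order: below it, no estimator that is never worse than TSLS gains a nonvanishing fraction of the risk. Even without a source, we obtain a feasible estimator that dominates TSLS and is asymptotically equivalent to limited information maximum likelihood (LIML) under many-instrument asymptotics.

## 1 Introduction

### 1.1 Motivation

IV studies of small populations often involve many weak instruments. A Mendelian randomization study of an underrepresented ancestry group may have over a thousand variants and only a few thousand participants. TSLS fitted to the target data is then biased toward least squares (Bekker, 1994; Bound et al., 1995). Exposure models from a larger population can help, but they may transport poorly. An analyst would like to use them with a guarantee that the result is no worse than the target-only analysis.

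Wang et al. (2026) pursue this goal with KNIVES, which aggregates candidate IV scores and corrects the resulting bias. Their guarantee (Corollary 2) compares asymptotic variances. It assumes strong instruments and an asymptotically normal target-only estimator, so it does not cover the case where that estimator is unreliable. In that case a guarantee is also harder to give. Without confounding, the pull of TSLS toward least squares is beneficial, and its risk can be far below the variance of the IV estimator that knows the true first stage. Even a perfect source can therefore cause negative transfer.

An exact guarantee amounts to dominating TSLS in the sense of decision theory. Earlier improvements on TSLS concern asymptotic risk (Hansen, 2017) or bias (Spiess, 2017). The closest work is Andrews and Mikusheva (2026). They prove that TSLS is inadmissible under squared error whenever $k\ge3$, in a Gaussian experiment with known covariance that allows heteroskedasticity and heterogeneous effects. Their gains are small with many instruments. For their class of shrinkage rules under homoskedasticity, the relative variance reduction at the unidentified point is below $10^{-9}$ once $k\ge21$. They ask whether a dominating estimator can gain more, and they note that their results do not cover estimated covariances.

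### 1.2 Our Contributions

We address both points, and the negative-transfer problem, in the homoskedastic constant-effect model.

First, we construct an explicit correction to TSLS that lowers its risk by a polynomially small amount at every parameter value, with the covariance unknown. We call it the *hedge*. Its size matters because a polynomial margin can pay for every error of a confidence set with noncoverage probability $k^{-50}$.

Second, we use this margin to pay for a *switch* from TSLS to the pilot, made when such a confidence set favors the pilot. The result dominates TSLS (Theorem 1), and the ratio of the two risks can tend to zero (Theorem 2). To our knowledge, no estimator was previously known to dominate TSLS and remain consistent under many-instrument asymptotics.

Third, we determine the cost of the guarantee (Theorem 3). Unconstrained consistent estimation from $m$ scores requires a concentration parameter of larger order than $\sqrt m$ (Chao and Swanson, 2005; Mikusheva and Sun, 2022). Exact protection raises this threshold to $\log k+\sqrt{m\log k}$.

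Several ideas are borrowed. The hedge uses integration by parts as in Stein (1981), the link between admissibility and Bayes rules in Brown (1971), and the principle that underdetermined linear systems can often be solved by differentiation (Gromov, 1986). Trading a small loss for a large gain goes back to Hodges and Lehmann (1952) and Bickel (1984), and our switch resembles the power enhancement of Fan et al. (2015). Our use of sign symmetry reflects the calibration condition in Theorem 2 of Andrews and Mikusheva (2026).

### 1.3 Organization of the Paper

Section 2 defines SHIELD, and Section 3 describes its inputs. Section 4 states the results, and Section 5 discusses their limits. The Supplementary Material contains all proofs.

## 2 A Framework for Transfer without Loss

### 2.1 The Model and the Target-Only Estimator

We condition on the source data and on an $n\times k$ instrument matrix $Z$ of rank $k$. The intercept and any covariates have been removed by an orthogonal change of basis. The target data satisfy
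$$
Y=\beta X+\epsilon,\qquad X=Z\pi+\nu,\tag{1}
$$
where the rows of $(\epsilon,\nu)$ are i.i.d. centered normal with an unknown nonsingular covariance. Nothing is assumed about the source population.

Let $\Omega$ be the covariance matrix of a row of $(Y,X)$, and define
$$
\rho=\frac{\Omega_{12}}{\Omega_{22}},\quad
\kappa=\frac{\sqrt{\det\Omega}}{\Omega_{22}},\quad
b=\frac{\beta-\rho}{\kappa},\quad
\mu=\frac{Z\pi}{\sqrt{\Omega_{22}}},\quad
\lambda=\|\mu\|^2 .
$$
Here $\lambda$ is the concentration parameter, and $b=0$ exactly when there is no confounding. We also write $\Lambda=\lambda(1+b^2)$ and $\Theta=k+\Lambda$.

Let $\mathbf P$ project onto the column space of $Z$, and let $Q=(Y,X)^\top\mathbf P(Y,X)$. The target-only TSLS estimator is $\hat\beta_{\rm T}=Q_{12}/Q_{22}$. Its bias has magnitude approximately $\kappa B$, where
$$
B=|b|\,k/(k+\lambda).
$$

Put $N=n-k$. In a fixed orthonormal basis of the orthogonal complement of the column space, $(Y,X)$ has coordinates $\xi_1,\dots,\xi_N$. These are i.i.d. $N_2(0,\Omega)$ and independent of $\mathbf P(Y,X)$. Set
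$$
\hat\Omega=N^{-1}\sum_i\xi_i\xi_i^\top,\qquad \hat\kappa=(\det\hat\Omega)^{1/2}/\hat\Omega_{22}.
$$

### 2.2 The Switch

**Inputs.** The first input is a list of subspaces $\mathcal V_1,\dots,\mathcal V_M$ of the column space of $Z$, chosen without the target values of $(Y,X)$. Write $m_j$ and $\mathbf P_j$ for their dimensions and projections. The second input is a real-valued pilot $\tilde\beta$ that is equivariant:
$$
\tilde\beta(c_1Y+c_2X,\;c_3X)=\{c_1\tilde\beta(Y,X)+c_2\}/c_3
\qquad\text{whenever }c_1c_3\ne0.\tag{2}
$$
The pilot may otherwise use the source and the entire target sample in any way.

**A confidence set.** Let $f_j$ be the upper $k^{-51}$ quantile of the $F(m_j,N)$ distribution. Define the sets of Anderson and Rubin (1949),
$$
\mathcal C_j=\{\theta:\|\mathbf P_j(Y-\theta X)\|^2\le m_jf_j\,(1,-\theta)\hat\Omega(1,-\theta)^\top\},
$$
and put $\mathcal C=\bigcap_j\mathcal C_j$. If $M\le k$, then at every parameter value, including $\pi=0$,
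$$
\Pr(\beta\notin\mathcal C)\le k^{-50}.\tag{3}
$$

**The switching rule.** Set $D=\tilde\beta-\hat\beta_{\rm T}$ if
$$
\operatorname{tr}(\hat\Omega^{-1}Q)\le k^2,\qquad
0<|\tilde\beta-\hat\beta_{\rm T}|\le k\hat\kappa,\qquad
\frac{\theta-\hat\beta_{\rm T}}{\tilde\beta-\hat\beta_{\rm T}}\ge\frac34\ \text{ for all }\theta\in\mathcal C,\tag{4}
$$
and set $D=0$ otherwise. The last condition ensures that switching lowers the loss whenever $\mathcal C$ covers $\beta$.

### 2.3 The Hedge and the SHIELD Estimator

Use disjoint groups of the vectors $\xi_i=(\xi_i^Y,\xi_i^X)^\top$, 32 vectors in total, to form the following statistics:

- $u_1,u_2,u_3$, each equal to $\xi^\top Q^{-1}\xi$ for one vector $\xi$;
- $v_1,\dots,v_7$, each equal to $\det(\xi,\xi')^2/(2\det Q)$ for two vectors $\xi,\xi'$;
- $q_1,q_2$, each equal to $3Q_{22}/\sum(\xi_i^X)^2$ over five vectors;
- $\hat\rho=\sum\xi_i^X\xi_i^Y/\sum(\xi_i^X)^2$ over five vectors.

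With $h=(k-15)/2$, the hedge is
$$
\begin{aligned}
\hat g={}&k^5h\,(\hat\beta_{\rm T}-\hat\rho)\,q_1q_2\,v_1v_2v_3v_4v_5\\
&\times\big[u_1u_2-8u_1v_6+6v_6v_7-(k-17)u_1u_2\{u_3-(k-10)v_6\}\big].
\end{aligned}\tag{5}
$$

The formula has the following origin. If TSLS were a posterior mean, the prior average of $(\beta-\hat\beta_{\rm T})\times\text{likelihood}$ would vanish identically. We find one differential operator that maps this product to a positive function at all parameter values. Its adjoint gives a correction that lowers the risk everywhere. That correction involves $\Omega$, and (5) is an unbiased estimate of it.

> **Algorithm SHIELD.**
> **Input:** the target data, the subspaces $\mathcal V_j$ and the pilot $\tilde\beta$.
> 1. Compute $\hat\beta_{\rm T}$ and $\mathcal C$.
> 2. Compute $D$ from (4) and $\hat g$ from (5).
>
> **Output:** $\hat\beta_{\rm S}=\hat\beta_{\rm T}+D+\hat g$.

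## 3 Practical Implementation

### 3.1 Choice of the Subspaces and the Pilot

Natural subspaces are the line spanned by each source score, the span of all source scores, and the full column space of $Z$. Scores outside that column space are first projected onto it.

One equivariant pilot is LIML on $\mathcal V_j$, by which we mean the minimizer over $\theta$ of
$$
\|\mathbf P_j(Y-\theta X)\|^2\big/\{(1,-\theta)\hat\Omega(1,-\theta)^\top\}.
$$
This is ordinary LIML for the full space and the simple IV estimator for a line.

Any other procedure, including KNIVES with fine-tuned learners, can be made equivariant. Replace $Y$ by $Y-(\hat\Omega_{12}/\hat\Omega_{22})X$, and scale both variables to unit residual variance. Choose their signs to make their inner products with a fixed nonzero score positive. Then run the procedure and transform the answer back.

### 3.2 IV Strength Evaluation

Let $\lambda_j=\|\mathbf P_j\mu\|^2$. The relevant measure of weakness of $\mathcal V_j$ is
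$$
\varrho_j=\left(\frac{\log k+\sqrt{m_j\log k}}{\lambda_j}\right)^{1/2}.
$$
When $\varrho_j$ is small and $b$ is bounded, the radius of $\mathcal C_j$ is at most of order $\kappa\varrho_j$. The algorithm does not need to know which subspace is best.

## 4 Theoretical Results

Throughout, $n\ge2k$ and $M\le k$, and MSE denotes finite-sample mean squared error. The table summarizes the results when $b$ tends to a nonzero limit, $\lambda=O(k)$, and the first stage lies in an $m$-dimensional candidate subspace.

| Strength | Conclusion | Result |
|---|---|---|
| Any $\lambda$ | SHIELD is strictly better than TSLS | Theorem 1 |
| $\lambda\gg\log k+\sqrt{m\log k}$ | Its relative risk tends to zero | Corollary 1 |
| $\lambda\ll\log k+\sqrt{m\log k}$ | No dominating estimator gains at first order | Corollary 2 |

**Theorem 1 (no negative transfer).** *There is an absolute constant $k_0$ such that the following holds for $k\ge k_0$. For every choice of subspaces, every pilot satisfying (2), and every $(\beta,\pi,\Omega)$,*
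$$
\mathrm{MSE}(\hat\beta_{\rm S})\le \mathrm{MSE}(\hat\beta_{\rm T})-\frac{\kappa^2}{2k\,\Theta^6}.
$$

**Remark 1.** The theorem places no bound on the causal effect or the instrument strength. The pilot may be inconsistent or have no moments. Because the inequality holds conditionally, it also holds after averaging over the source data and $Z$.

The next result shows that SHIELD has essentially the risk of the pilot, with the pilot's error truncated at the order of the TSLS bias.

**Theorem 2 (gains).** *Fix $\bar b<\infty$ and let $e=(\tilde\beta-\beta)/\kappa$. There are constants $k_1,C_1,C_2$, depending only on $\bar b$, with the following property. Suppose $k\ge k_1$, $|b|\le\bar b$, and $B\ge C_1\varrho_j$ for some $j$. Then $\mathrm{MSE}(\hat\beta_{\rm T})\ge\kappa^2B^2/2$, while*
$$
\frac{\mathrm{MSE}(\hat\beta_{\rm S})^{1/2}}{\kappa}
\le\Big\{E\big[e^2\mathbf 1\{|e|\le B/20\}\big]+2B^2\Pr(|e|>B/20)\Big\}^{1/2}+C_2k^{-4}.\tag{6}
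$$
*Moreover, $(E\hat g^2)^{1/2}\le C_2\kappa k^{-4}$ and*
$$
\Pr(\hat\beta_{\rm S}\ne\tilde\beta+\hat g)\le\Pr(|e|>B/20)+k^{-40}.
$$

**Corollary 1.** *Let $k\to\infty$, $b\to b_0\in\mathbb R\setminus\{0\}$, $\lambda=O(k)$, and $\varrho_j\to0$ for some sequence of indices $j$.*

*(a) For every pilot with $e\to0$ in probability,*
$$
\frac{\mathrm{MSE}(\hat\beta_{\rm S})}{\mathrm{MSE}(\hat\beta_{\rm T})}\to0,
\qquad \hat\beta_{\rm S}-\tilde\beta=O_p(\kappa k^{-4}).
$$
*LIML on $\mathcal V_j$ is such a pilot.*

*(b) If $m_j=1$ and the pilot is LIML on $\mathcal V_j$, then $\mathrm{MSE}(\hat\beta_{\rm S})\sim\kappa^2(1+b^2)/\lambda_j$. If also $Z\pi\in\mathcal V_j$, this equals $\operatorname{var}(\epsilon_1)/\|Z\pi\|^2$, the asymptotic variance attained with a known first stage.*

**Remark 2.** Take $M=1$ and let $\mathcal V_1$ be the full column space, so that no source is used. Then SHIELD with the LIML pilot dominates TSLS. Under the conditions of Corollary 1 it has the limiting distribution of LIML as soon as $\lambda/\sqrt{k\log k}\to\infty$. This includes the regime $\lambda\asymp k$ of Bekker (1994), where TSLS is inconsistent.

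We now show that the logarithmic factors are necessary, even if the source identifies exactly the right subspace and $\Omega$ is known.

**Theorem 3 (the cost of the guarantee).** *Let $k\ge k_0$ and fix $\Omega$. Let $\check\beta$ be any estimator with $\mathrm{MSE}(\check\beta)\le\mathrm{MSE}(\hat\beta_{\rm T})$ for all $\beta$ and all $\pi\ne0$. Fix $b$, $\lambda>0$, and an $m$-dimensional subspace $\mathcal V$ of the column space of $Z$. Let $\operatorname{ave}$ denote the uniform average over $\{\mu\in\mathcal V:\|\mu\|^2=\lambda\}$. Then, for an absolute constant $C$,*
$$
\operatorname{ave}\{\mathrm{MSE}(\hat\beta_{\rm T})-\mathrm{MSE}(\check\beta)\}
\le \frac{C\kappa^2(1+|b|)}{k}\exp\left\{\frac12\min\left(\Lambda,\frac{\Lambda^2}{2m}\right)\right\}.
$$

**Corollary 2.** *In Theorem 3, let $k\to\infty$, $b\to b_0\in\mathbb R\setminus\{0\}$, and $\lambda=o(\log k+\sqrt{m\log k})$. Then*
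$$
\operatorname{ave}\mathrm{MSE}(\check\beta)\big/\operatorname{ave}\mathrm{MSE}(\hat\beta_{\rm T})\to1.
$$

## 5 Discussion

Exact protection against negative transfer is compatible with the full first-order benefit of transfer. Its cost is a logarithmic increase in the instrument strength at which that benefit begins.

Our results assume valid instruments, a constant effect and homoskedastic normal errors. Andrews and Mikusheva (2026) obtain their smaller gains for all $k\ge3$ and in a model that allows heteroskedasticity and heterogeneous effects. Whether unbounded gains persist there remains open.

We have not evaluated $k_0$, and the exponent 50 in (3) is conservative. The results therefore establish what is possible and its order, and we make no claim about the size of the gains at current sample sizes. We also do not claim that SHIELD is admissible.

Finally, the benchmark and the loss matter. When $\Omega$ is known up to scale, the maximum likelihood estimator of the direction of $(\beta,1)$ is admissible under an angular loss (Anderson et al., 1985). No analogue of Theorem 1 can hold for that benchmark and loss.

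## Supplementary Material

### S1 Reduction and Notation

Both $D$ and $\hat g$ are multiplied by $c_1/c_3$ under the transformation in (2). Hence $\hat\beta_{\rm S}$ is equivariant, and we may assume $\Omega=I$, so that $\kappa=1$ and $\beta=b$. For Theorem 3 we simply apply the same fixed transformation to $\check\beta$.

In an orthonormal basis of the column space, we then observe independent vectors
$$
X\sim N(\mu,I_k),\qquad Y\sim N(b\mu,I_k),
$$
together with independent standard normal residual vectors. From now on, $X$ and $Y$ denote these $k$-vectors. Write
$$
s=\|Y\|^2,\quad x=X^\top Y,\quad q=\|X\|^2,\quad t=s+q,\quad \Delta=sq-x^2,\quad \delta=x/q .
$$
Thus $\delta$ is TSLS. Let $P_0$ be the law at $\mu=0$, and let $\|\cdot\|_r$ denote the $L^r$ norm. The constants $c,C$ are absolute, except in Section S4, where they may depend on $\bar b$. We take $k$ large enough that all fixed-order inverse chi-square moments used below exist.

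### S2 The Hedge

**Lemma S1.** *For all $(b,\mu)$,*
$$
E\{\hat g(b-\delta)\}\ge\frac1{2k\Theta^6},\qquad E\hat g^2\le\frac{C}{k^2\Theta^6}.
$$

**Proof.** *Step 1: the likelihood.* The likelihood ratio with respect to $P_0$ is $\exp\{\mu^\top(X+bY)-\Lambda/2\}$. Averaging over rotations shows that the density of $(s,x,q)$ is proportional to $F(z)p_0$ on the cone $\{s,q,\Delta>0\}$, where
$$
p_0=\Delta^{(k-3)/2}e^{-t/2},\qquad z=q+2bx+b^2s,\qquad F(z)=\psi_k(\lambda z),
$$
$$
\psi_k(y)=\sum_{i\ge0}\frac{(y/4)^i}{i!\,(k/2)_i}.
$$
Here $(a)_i$ is the rising factorial. We have $\psi_k'=\psi_{k+2}/(2k)$. Since $(a+1)_i^2\ge(a)_i(a+2)_i$ for $a>0$, the Cauchy–Schwarz inequality gives $\psi_{k+2}^2\le\psi_k\psi_{k+4}$ on $[0,\infty)$. Therefore
$$
(F')^2\le\frac{k+2}{k}FF''\le2FF''.\tag{S1}
$$

*Step 2: a differential inequality.* Put
$$
w=bq-x=q(b-\delta),\qquad H=wF(z),\qquad \Box=\partial_x^2-4\partial_s\partial_q.
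$$
Direct differentiation gives
$$
\partial_xH=-F+2bwF',\qquad \Box H=-4b(1+b^2)F',\qquad \partial_x\Box H=-8b^2(1+b^2)F''.
$$
On the cone, $w^2\le(1+b^2)(q^2+x^2)\le(1+b^2)t^2$. By (S1),
$$
|2bwF'|\le\frac F2+\frac{2b^2w^2(F')^2}{F}\le\frac F2+4b^2(1+b^2)t^2F''.
$$
It follows that
$$
-\partial_xH-\tfrac12t^2\,\partial_x\Box H\ \ge\ F/2.\tag{S2}
$$
The operator on the left does not involve the parameters.

*Step 3: integration by parts.* Multiply (S2) by $p=p_0\Delta^{-6}=\Delta^he^{-t/2}$ and integrate. For $h>3$, the extension of $p$ by zero is $C^3$. It decays exponentially in $t$, while $H$ and its derivatives grow as $e^{O(\sqrt t)}$. There are thus no boundary terms, and
$$
\int H\,\partial_x\{p+\tfrac12\Box(t^2p)\}\ge\frac12\int Fp.\tag{S3}
$$
For any smooth $\phi$,
$$
\Box\{\phi(t)\Delta^h\}=-4\phi''\Delta^h-\{4ht\phi'+2h(2h+1)\phi\}\Delta^{h-1}.
$$
Taking $\phi=t^2e^{-t/2}$ gives
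$$
p+\tfrac12\Box(t^2p)=e^{-t/2}\big\{-\tfrac12(t^2-8t+6)\Delta^h+ht^2(t-2h-5)\Delta^{h-1}\big\}.
$$
On functions of $(t,\Delta)$ we have $\partial_x=-2x\partial_\Delta$. Put $u=t/\Delta$ and $v=1/\Delta$. Then (S3) reads
$$
E\{\gamma\,(b-\delta)\}\ge\tfrac12E\Delta^{-6},\tag{S4}
$$
where
$$
\gamma=h\,\delta q^2v^5\big[u^2-8uv+6v^2-(k-17)u^2\{u-(k-10)v\}\big].
$$

*Step 4: the unknown covariance.* Given $(X,Y)$, the statistics $u_i,v_i,q_i,\hat\rho$ are independent, with means $u,v,q,0$. Their second moments are at most $3u^2$, $6v^2$, $3q^2$ and $1/3$. No factor is repeated within a monomial of (5), so $E(\hat g\mid X,Y)=k^5\gamma$. Since $(1+\delta^2)q^4\le t^4$, we also have
$$
\{E(\hat g^2\mid X,Y)\}^{1/2}\le Ck^6t^2v^5(u^2+v^2+ku^3+k^2u^2v).\tag{S5}
$$

*Step 5: moments.* Rotate the two columns of $(Y,X)$ so that the second has mean zero. This gives
$$
\Delta=A_1A_2,\qquad t=A_1+A_2+A_3,
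$$
with independent $A_1\sim\chi^2_k(\Lambda)$, $A_2\sim\chi^2_{k-1}$ and $A_3\sim\chi^2_1$. By Jensen's inequality, $E\Delta^{-6}\ge(k\Theta)^{-6}$. Together with (S4), this proves the first claim.

The ratios $A_1/\Theta$ and $A_2/k$ have uniformly bounded positive and negative moments of each fixed order. For the negative moments of $A_1/\Theta$, note that $A_1$ is stochastically larger than $\chi_k^2$. When $\Lambda>k$, combine this with $\Pr(A_1<\Lambda/4)\le e^{-\Lambda/8}$ and the Cauchy–Schwarz inequality. Hence, for each fixed $r$,
$$
\|t\|_r\le C\Theta,\qquad \|v\|_r\le C/(k\Theta),\qquad \|u\|_r\le C/k.
$$
Applying Hölder's inequality to (S5) gives
$$
\|\hat g\|_2\le Ck^6\Theta^2(k\Theta)^{-5}k^{-2}=Ck^{-1}\Theta^{-3}.\qquad\blacksquare
$$

### S3 Proof of Theorem 1

Since $2D\hat g\le D^2/2+2\hat g^2$,
$$
\mathrm{MSE}(\hat\beta_{\rm S})-\mathrm{MSE}(\delta)\le-2E\{\hat g(b-\delta)\}+3E\hat g^2+\mathcal E,
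$$
where $\mathcal E=E\{\tfrac32D^2-2D(b-\delta)\}$. By Lemma S1, it suffices to prove
$$
\mathcal E\le Ck^{-3}\Theta^{-6}.\tag{S6}
$$

Let $P^\circ$ be the law under which $X$ has mean zero and $Y$ still has mean $b\mu$. Under both the true law and $P^\circ$,
$$
\|D\|_8\le k\|\hat\kappa\|_8\le Ck,\qquad \|\delta\|_8\le\|\sqrt{s/q}\|_8\le C\sqrt\Theta.
$$
We first show that
$$
\mathcal E\le Ck\Theta\sqrt{p_*},\tag{S7}
$$
where $p_*\le2k^{-50}$ and $p_*$ is the probability, under one of these two laws, of a subset of $\{D\ne0\}$.

*Case $\lambda\ge1$.* By (4), the integrand of $\mathcal E$ is nonpositive when $b\in\mathcal C$. Also $|b|\le\sqrt\Theta$. The Cauchy–Schwarz inequality gives (S7) with $p_*=\Pr(D\ne0,\ b\notin\mathcal C)$, and (3) bounds $p_*$.

*Case $\lambda<1$.* Here $b$ is not bounded in terms of $\Theta$, so we use symmetry. Set $p_*=P^\circ(D\ne0)$.

Consider the parameter values $(b',\mu')=(-r,-b\mu/r)$. Their laws converge to $P^\circ$ in total variation as $r\to\infty$. On $\{D>0\}$, condition (4) gives $\mathcal C\subset(\delta,\infty)$. Thus
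$$
\{D>0,\ \delta\ge-r\}\subset\{b'\notin\mathcal C\}.
$$
Applying (3) and letting $r\to\infty$ shows that $P^\circ(D>0)\le k^{-50}$. The event $\{D<0\}$ is treated in the same way, so $p_*\le2k^{-50}$.

The true law has density $\exp(\mu^\top X-\lambda/2)$ with respect to $P^\circ$, and this density has bounded fourth moment. Hölder's inequality therefore gives
$$
E(\tfrac32D^2+2|D\delta|)\le Ck\Theta\sqrt{p_*}.
$$
Changing the sign of the entire exposure vector, including its residual coordinates, preserves $P^\circ$ and changes the sign of $D$. Hence
$$
|b\,ED|=|b|\,e^{-\lambda/2}\,\big|E^\circ\{D\sinh(\mu^\top X)\}\big|
\le C|b|\sqrt\lambda\,k\sqrt{p_*}\le Ck\sqrt{\Theta p_*}.
$$
We used $\|\sinh(\mu^\top X)\|_4\le C\sqrt\lambda$ under $P^\circ$. This proves (S7).

If $\Theta\le k^3$, then (S7) gives $\mathcal E\le Ck^{-24}\Theta\le Ck^{-3}\Theta^{-6}$.

Suppose instead that $\Theta>k^3$. On $\{D\ne0\}$ we have $t/\operatorname{tr}\hat\Omega\le k^2$. So either $t\le\Theta/8$ or $\operatorname{tr}\hat\Omega\ge\Theta/(8k^2)$. Under either law, $t$ is chi-square with noncentrality at least $\Theta/2$, so the first event has probability at most $e^{-\Theta/16}$. Since $N\operatorname{tr}\hat\Omega\sim\chi^2_{2N}$ and $N\ge k$, the second has probability at most $e^{-c\Theta/k}$. Therefore $p_*\le2\exp(-c\Theta^{2/3})$, and (S6) again follows. ∎

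### S4 Proofs of Theorem 2 and Corollary 1

Write $L=\log k$ and $m=m_j$. We use normal tail bounds and the inequality of Laurent and Massart (2000),
$$
\Pr(|\chi_d^2-d|>2\sqrt{dy}+2y)\le2e^{-y}.
$$
Cross products of standard normal vectors are handled by polarization. Because $m\le k\le N$, the same inequality gives
$$
mf_j\le m+C(\sqrt{mL}+L).
$$

In a basis of $\mathcal V_j$, write the projected data as $\mu_j(b,1)+W$, where $\|\mu_j\|^2=\lambda_j$ and $W$ is an $m\times2$ standard normal matrix. There is an event $\mathcal G$ of probability at least $1-k^{-40}$ on which $b\in\mathcal C$ and
$$
\|W^\top W-mI\|\le C(\sqrt{mL}+L),\qquad \|W^\top\mu_j\|\le C\sqrt{\lambda_jL},
$$
$$
\|\hat\Omega-I\|\le C\sqrt{L/k},\qquad t\le C\Theta,
$$
$$
|X^\top(Y-bX)+bk|+|q-k-\lambda|\le C\sqrt{(k+\lambda)L}.
$$
The last inequality implies that, on $\mathcal G$,
$$
\big||\delta-b|-B\big|\le C\sqrt{L/(k+\lambda)}\le C\varrho_j.\tag{S8}
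$$

For $\theta\in\mathcal C_j$, put $y=\sqrt{\lambda_j}\,|\theta-b|/\sqrt{1+\theta^2}$. On $\mathcal G$, dividing the inequality that defines $\mathcal C_j$ by $1+\theta^2$ gives
$$
y^2-Cy\sqrt L\le C(\sqrt{mL}+L).
$$
Thus $|\theta-b|\le C\varrho_j(1+\bar b+|\theta-b|)$. Since $\varrho_j\le\bar b/C_1$, taking $C_1$ large yields
$$
\mathcal C_j\subset[b-C\varrho_j,\ b+C\varrho_j].\tag{S9}
$$
Enlarge $C_1$ so that $C\varrho_j\le B/20$ in (S8) and (S9). The lower bound on the risk of TSLS now follows from (S8).

Next, $\sqrt{L/\lambda}\le\varrho_j\le\bar bk/(C_1\lambda)$, so $\lambda\le Ck^2/L$. For large $k$, we therefore have $\operatorname{tr}(\hat\Omega^{-1}Q)\le k^2$ and $\hat\kappa\ge1/2$ on $\mathcal G$.

On $\mathcal G\cap\{|e|\le B/20\}$,
$$
0.9B\le|\tilde\beta-\delta|\le1.1B,\qquad \sup_{\theta\in\mathcal C}|\theta-\tilde\beta|\le B/10.
$$
The ratio in (4) is then at least $8/9$, so the switch occurs and $\delta+D=\tilde\beta$.

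On the rest of $\mathcal G$, coverage and (4) give
$$
(\delta+D-b)^2\le(\delta-b)^2\le2B^2.
$$
Off $\mathcal G$, the moment bounds of Section S3 give
$$
\|(\delta+D-b)\mathbf 1_{\mathcal G^c}\|_2\le Ck\cdot k^{-10}.
$$
Finally, $\|\hat g\|_2\le Ck^{-4}$ by Lemma S1. Minkowski's inequality proves (6), and the remaining claims have been established along the way. ∎

**Proof of Corollary 1.** Here $B$ is bounded away from zero and infinity, so Theorem 2 applies. The convergence claims in (a) follow by bounded convergence. On $\mathcal G$ the set $\mathcal C_j$ is nonempty, so it contains LIML on $\mathcal V_j$. That pilot is thus consistent by (S9).

For (b), let $a$ be a unit vector spanning $\mathcal V_j$. Then
$$
e=\frac{a^\top(Y-bX)}{a^\top X},
$$
and the numerator is $N(0,1+b^2)$. For fixed $\eta\in(0,1)$, we have $|a^\top X|\ge(1-\eta)\sqrt{\lambda_j}$ except with probability $e^{-\eta^2\lambda_j/2}$. The expression in braces in (6) is therefore at most
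$$
\frac{1+b^2}{(1-\eta)^2\lambda_j}+Ce^{-c_\eta\lambda_j}.
$$
Letting $\eta\downarrow0$ after $k\to\infty$ gives the upper bound.

By (a), $\{\lambda_j/(1+b^2)\}^{1/2}(\hat\beta_{\rm S}-b)$ converges in law to $N(0,1)$. Fatou's lemma gives the matching lower bound. In the original units, $\kappa^2(1+b^2)/\lambda=\operatorname{var}(\epsilon_1)/\|Z\pi\|^2$. ∎

### S5 Proofs of Theorem 3 and Corollary 2

*Step 1: TSLS is close to a Bayes rule.* Consider the prior under which $b=\pm1$ with equal probability and, independently, $\mu\sim N(0,I_k/k)$. Given $b$, the marginal likelihood ratio with respect to $P_0$ is
$$
(1+2/k)^{-k/2}\exp\{\|X+bY\|^2/(2k+4)\}.
$$
The posterior mean is therefore $\delta_*=\tanh\{x/(k+2)\}$. The prior predictive law $\bar P$ satisfies $d\bar P/dP_0\ge\exp(-1)$.

Under $\bar P$, we have $\|x\|_6\le C\sqrt k$ and $\|q^{-1}-(k+2)^{-1}\|_4\le Ck^{-3/2}$. Since $|\tanh y-y|\le|y|^3/3$, it follows that $\bar E(\delta-\delta_*)^2\le Ck^{-2}$.

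The Bayes risk of $\check\beta$ is at most that of $\delta$. Subtracting the Bayes risk of $\delta_*$ from both gives
$$
\bar E(\check\beta-\delta_*)^2\le\bar E(\delta-\delta_*)^2.
$$
By the triangle inequality and the lower bound on $d\bar P/dP_0$,
$$
E_0(\check\beta-\delta)^2\le Ck^{-2}.\tag{S10}
$$

*Step 2: change of measure.* Now fix $b$ as in the theorem. Let $\ell_\mu$ be the likelihood ratio of $(b,\mu)$ with respect to $P_0$, and let $\bar\ell=\operatorname{ave}\ell_\mu$. We have
$$
(\delta-b)^2-(\check\beta-b)^2\le2|\check\beta-\delta|\,|\delta-b|.
$$
By (S10), the average gain is at most
$$
Ck^{-1}\big[E_0\{\bar\ell^{\,2}(\delta-b)^2\}\big]^{1/2}.
$$

The risk of TSLS is at most $C(1+b^2)$ at every first stage. Indeed,
$$
\delta-b=\frac{X^\top(Y-b\mu)}{q}-\frac{b\,X^\top(X-\mu)}{q}.
$$
The first term has second moment at most $1/(k-2)$. The second is bounded in absolute value by $|b|\,\|X-\mu\|/\|X\|$, whose second moment is at most $Cb^2$.

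Also,
$$
\ell_\mu\ell_{\mu'}=\exp\{(1+b^2)\mu^\top\mu'\}\,\ell_{\mu+\mu'}.
$$
For $\omega$ uniform on the unit sphere of $\mathbb R^m$, we conclude that
$$
E_0\{\bar\ell^{\,2}(\delta-b)^2\}\le C(1+b^2)Ee^{\Lambda\omega_1}
\le C(1+b^2)\exp\{\min(\Lambda,\Lambda^2/(2m))\}.
$$
The last step uses $|\omega_1|\le1$ and $Ee^{\Lambda\omega_1}=\psi_m(\Lambda^2)\le e^{\Lambda^2/(2m)}$. This proves Theorem 3.

Under the conditions of Corollary 2, $\min(\Lambda,\Lambda^2/(2m))=o(\log k)$, so the average gain is at most $k^{-1+o(1)}$. Moreover, $\lambda=o(k)$, so $B\to|b_0|$. The first inequality in (S8), which needs only bounded $b$, keeps the risk of TSLS bounded away from zero. The corollary follows. ∎
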